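\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\capa}{\mathbf D}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\KL}{\operatorname{KL}}

\begin{document}
\title{The capacity of Kronecker representations and sums of linear transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_1,\dots,L_k$ be irreducible and coprime $d\times d$ integer matrices. We view them as a stable representation $L$ of the Kronecker quiver and attach to it a capacity $\capa(L)$, defined with the trace norm. We prove that $|L_1A+\dots+L_kA|\ge(\capa(L)-o(1))|A|$ for finite sets $A\subset\ZZ^d$. Since $\capa(L)\ge(\sum_i|\det L_i|^{1/d})^d$, this settles Bukh's conjecture on sums of linear transformations, as formulated by Conlon and Lim, for all $k$ and $d$. We also give a character formula for $\capa(L)$. It shows that our constant is optimal for all commuting tuples and for some non-commuting ones, including one in which every $L_i$ is singular. The main tools are a Kempf--Ness argument and entropy inequalities governed by the semi-stability of bipartite quiver representations.
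\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $L=(L_1,\dots,L_k)$ be a tuple of $d\times d$ integer matrices. For a set $A$ of vectors, write
$$
L(A)=L_1A+\dots+L_kA=\{L_1a_1+\dots+L_ka_k\mid a_1,\dots,a_k\in A\}.
$$
We study the growth constant
$$
\gamma(L)=\liminf_{|A|\to\infty}\frac{|L(A)|}{|A|},
$$
where $A$ ranges over the finite subsets of $\ZZ^d$. For compact subsets of $\RR^d$, the Brunn--Minkowski inequality bounds the ratio of volumes from below by $(\sum_i|\det L_i|^{1/d})^d$. Bukh conjectured that this bound persists in $\ZZ^d$ when $L$ is non-degenerate. Conlon and Lim \cite{CLa} identified the appropriate hypotheses.
\begin{itemize}
\item $L$ is \emph{irreducible} if there are no subspaces $U,U'\le\QQ^d$ with $0<\dim U=\dim U'<d$ and $L_iU\subseteq U'$ for all $i$.
\item $L$ is \emph{coprime} if there are no $g,g'\in\GL_d(\QQ)$ with $|\det g\det g'|<1$ such that all the $gL_ig'$ are integer matrices.
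\end{itemize}

\begin{conj}[Bukh; see \cite{CLa}]
If $L$ is irreducible and coprime, then
$$
|L_1A+\dots+L_kA|\ge\big(|\det L_1|^{1/d}+\dots+|\det L_k|^{1/d}\big)^d|A|-o(|A|).
$$
\end{conj}

Bukh \cite{Buk} proved the case $d=1$, and Mudgal \cite{Mud} obtained early results in higher dimensions. Conlon and Lim \cite{CLa} proved the case $k=2$. Following work of Krachun and Petrov \cite{KP}, they then computed $\gamma(L)$ for tuples that commute after a change of bases \cite{CLb}. For invertible $L_i$, Lopez Bruch, Jing and Mudgal \cite{LJM} proved that $\gamma(L)\ge k^d$, along with further cases of the conjecture for even $k$. To our knowledge, the conjecture has remained open in general for $k\ge3$.

Both hypotheses belong to quiver invariant theory. The tuple $L$ is a representation of the Kronecker quiver with $k$ arrows:
$$
\QQ^d\ \xrightarrow{\ L_1,\ \dots,\ L_k\ }\ \QQ^d .
$$
A non-zero tuple is irreducible exactly when it is $\sigma$-stable over $\QQ$ for the weight $\sigma=(1,-1)$. Coprimality is a semi-stability condition with lattices in place of subspaces.

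Chindris and Derksen \cite{CD} showed that Brascamp--Lieb constants are capacities of bipartite quiver representations. They also showed that semi-stability decides positivity of the capacity, and that the Kempf--Ness theorem computes it by moving the representation into a geometric position. In this paper, we apply their approach to sumsets.

\subsection{Our results}
For a real square matrix $M$, put $|M|=(M^TM)^{1/2}$ and let $\|M\|_1=\tr|M|$ be its trace norm. We define the \emph{capacity} of $L$ by
$$
\capa(L)=\inf\Big\{\Big(\frac1d\sum_{i=1}^k\|gL_ig'\|_1\Big)^d\ \Big|\ g,g'\in\SL_d(\RR)\Big\}.
$$
Replacing $\|\cdot\|_1$ by the squared Frobenius norm gives the operator capacity used in \cite{CD}. The trace norm is orthogonally invariant, so $\capa(gLg')=|\det g\det g'|\,\capa(L)$ for all $g,g'\in\GL_d(\RR)$.

\begin{theorem}\label{main}
If $L$ is irreducible and coprime, then every finite set $A\subset\ZZ^d$ satisfies
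$$
|L_1A+\dots+L_kA|\ge\capa(L)\,|A|-o(|A|).
$$
\end{theorem}

We call a real tuple $M=(M_1,\dots,M_k)$ \emph{geometric} if $\sum_i|M_i|=\sum_i|M_i^T|=I$.

\begin{theorem}\label{second}
Let $L$ be irreducible and coprime.
\begin{enumerate}
\item \textbf{(Bukh's conjecture)} We have $\gamma(L)\ge\capa(L)\ge\big(\sum_i|\det L_i|^{1/d}\big)^d$.
\item \textbf{(A character formula)} If $g,g'\in\GL_d(\RR)$ and $M=gLg'$ is geometric, then $\capa(L)=|\det g\det g'|^{-1}$.
\item \textbf{(Optimality)} If, in addition, $M(\Omega)\subseteq\Omega$ for some convex body $\Omega\subset\RR^d$, then $\gamma(L)=\capa(L)$.
\end{enumerate}
\end{theorem}

Section \ref{final-sec} contains examples. They include a new proof of the formula of \cite{CLb} and the optimal bound
$$
|e_1\times A+e_2\times A+e_3\times A|\ge(8-o(1))|A|\qquad(A\subset\ZZ^3),
$$
where $\times$ is the cross product and all three determinants vanish.

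The proof splits $A$ into cosets of a lattice compatible with $L$. Coprimality shows that no entropy is lost in the finite quotient (Section \ref{entropy-sec}). Stability lets us choose the lattice so that the sums are almost periodic along it (Section \ref{period-sec}). Inside the cosets, a Kempf--Ness argument produces a coupling that gains the factor $\capa(L)$ (Section \ref{geom-sec}).

Several ingredients come from elsewhere. Entropy inequalities of the type we need were introduced by Anantharam, Jog and Nair \cite{AJN}, and a version for finite abelian groups is due to Lau and Nair \cite{LN}. Our proof in Section \ref{entropy-sec} is an entropic form of Ball's convolution argument (see \cite{BCCT}). Using Freiman's theorem and smoothing to reach a continuous inequality follows Tao \cite{Tao}; Freiman's theorem is also central to \cite{KP,CLb}. The sampling argument is that of Croot and Sisask \cite{CS}. The Brownian coupling is Lehec's method \cite{Leh}, and the inequality it yields is a relative of the forward-reverse Brascamp--Lieb inequalities of \cite{CoL}.

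\section{Entropy inequalities from semi-stability}\label{entropy-sec}

All discrete random variables in this paper are finitely supported. We write $H$ for Shannon entropy, $h$ for differential entropy and $\KL$ for relative entropy, using natural logarithms. For a random vector $X$, let
$$
L[X]=L_1X_1+\dots+L_kX_k,
$$
where $X_1,\dots,X_k$ are independent copies of $X$. We denote by $L^{(i)}$ the tuple obtained from $L$ by replacing $L_i$ with $0$.

\begin{prop}\label{finite}
Let $G,G'$ be finite abelian groups, let $L^1,\dots,L^m$ be $k$-tuples of homomorphisms $G\to G'$, and let $c_1,\dots,c_m\ge0$. Assume that $\log|U|\le\sum_jc_j\log|L^j(U)|$ for every subgroup $U\le G$. Then every $G$-valued random variable $X$ satisfies
$$
H(X)\le\sum_jc_jH(L^j[X]).
$$
\end{prop}

\begin{proof}
We pass to a bipartite quiver with sources $v\in\ZZ/k\ZZ$ and sinks $(j,w)$, where $1\le j\le m$ and $w\in\ZZ/k\ZZ$. Given probability measures $\mu=(\mu_v)_v$ on $G$, take independent $X_v\sim\mu_v$ and set
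$$
Y_{j,w}=\sum_{i=1}^kL^j_iX_{w+i},\qquad \Phi(\mu)=\sum_vH(X_v)-\sum_{j,w}c_jH(Y_{j,w}).
$$
By compactness, $\Phi$ attains a maximum $\Phi_0$. Taking all $\mu_v$ equal to the law of $X$, we see that it suffices to prove $\Phi_0\le0$.

Let $\mu'$ be a second tuple, with independent variables $X'_v$, and put $Z=(X_v+X'_v)_v$. Then
\begin{align*}
H(X_v)+H(X_v')&=H(X_v+X_v')+H(X_v\mid Z),\\
H(Y_{j,w})+H(Y'_{j,w})&\ge H(Y_{j,w}+Y'_{j,w})+H(Y_{j,w}\mid Z),
\end{align*}
because $Y_{j,w}+Y'_{j,w}$ is a function of $Z$. The $X_v$ remain independent given $Z$. Therefore
$$
\Phi(\mu)+\Phi(\mu')\le\Phi(\mu*\mu')+\Phi_0,
$$
so the maximisers are closed under convolution. They are also closed under translation and under cyclic shifts of the index $v$.

Convolving the $k$ cyclic shifts of a maximiser gives a maximiser $(\lambda,\dots,\lambda)$. After a translation, $0$ lies in the support of $\lambda$. The convolution powers of $\lambda$ then converge to the uniform measure on a subgroup $U$. By continuity,
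$$
\Phi_0=k\Big(\log|U|-\sum_jc_j\log|L^j(U)|\Big)\le0.\qedhere
$$
\end{proof}

Suppose that $L$ is irreducible and coprime and has at most one non-zero member. Then $d=1$ and that member is $\pm1$, so Theorem \ref{main} is trivial. \emph{Until the end of the proof of Theorem \ref{main}, we assume that $L$ is irreducible and coprime, with at least two non-zero members.} We record three consequences.

First, irreducibility gives
\begin{equation}\label{stable}
\dim L(U)\ge\dim U+1\qquad(0\ne U\lneq\QQ^d).
\end{equation}

Second, $L^{(i)}(\QQ^d)=\QQ^d$ for every $i$. Otherwise $U'=L^{(i)}(\QQ^d)$ is a non-zero proper subspace. Its preimage under $L_i$ contains a subspace $U$ of dimension $\dim U'$, and $L(U)\subseteq U'$ contradicts \eqref{stable}.

Third, if $\Lambda,\Lambda'\subset\QQ^d$ are lattices of rank $d$, then
\begin{equation}\label{lattice}
L(\Lambda)\subseteq\Lambda'\ \Longrightarrow\ \covol\Lambda'\le\covol\Lambda .
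\end{equation}
To see this, write $\Lambda=g'\ZZ^d$ and $\Lambda'=g^{-1}\ZZ^d$ and apply coprimality. In particular, $L(\ZZ^d)=\ZZ^d$.

By an \emph{intertwiner} we mean a pair $(\varphi,\psi)$ of $d\times d$ integer matrices such that $L_i\varphi=\psi L_i$ for all $i$ and $|\det\varphi|=|\det\psi|\ne0$.

\begin{corollary}\label{ent}
Let $X$ be a random vector in $\ZZ^d$.
\begin{enumerate}
\item For every intertwiner, $H(X\bmod\varphi\ZZ^d)\le H(L[X]\bmod\psi\ZZ^d)$.
\item For every $i$, we have $H(X)\le(1-\frac1d)H(L[X])+\frac1dH(L^{(i)}[X])\le H(L[X])$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Take $G=\ZZ^d/\varphi\ZZ^d$ and $G'=\ZZ^d/\psi\ZZ^d$. For a subgroup $U=\Lambda/\varphi\ZZ^d$, \eqref{lattice} gives
$$
|L(U)|=\frac{|\det\psi|}{\covol(L(\Lambda)+\psi\ZZ^d)}\ge\frac{|\det\varphi|}{\covol\Lambda}=|U|.
$$
Now apply Proposition \ref{finite}.

(2) The second inequality holds because adding an independent variable does not decrease entropy. For the first, consider
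$$
f(U)=\dim U-(1-\tfrac1d)\dim L(U)-\tfrac1d\dim L^{(i)}(U).
$$
By \eqref{stable} and the equality $L^{(i)}(\QQ^d)=\QQ^d$, we have $f\le0$ on rational subspaces. Over $\overline\QQ$ we have $f(U+U')+f(U\cap U')\ge f(U)+f(U')$, so $f$ has a largest maximiser. This subspace is Galois invariant, hence rational. Thus $f\le0$ over $\overline\QQ$.

The assertion $f\le0$ is a first-order sentence, so it holds over $\overline{\mathbb F}_p$ for all large primes $p$. Proposition \ref{finite} with $G=G'=\mathbb F_p^d$ gives the desired inequality modulo $p$. For large $p$, reduction modulo $p$ changes none of the three entropies.
\end{proof}

\section{Almost periods from stability}\label{period-sec}

Fix $K>0$. In this section, constants implied by $O(\cdot)$ and $\ll$ depend only on $L$ and $K$. We let $A\subset\ZZ^d$ be a large finite set with $|L(A)|\le K|A|$, and we let $X$ be uniform on $A$. The laws of $L[X]$ and $L^{(i)}[X]$ are denoted by $\nu$ and $\nu^{(i)}$.

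\begin{theorem}\label{period}
Let $F\subset\ZZ^d$ be finite and let $\delta>0$. If $|A|$ is large enough in terms of $L,K,F,\delta$, then there is an intertwiner $(\varphi,\psi)$ such that
$$
\|\nu(\cdot+\psi b)-\nu\|_{\ell^1}\le\delta\qquad\text{for all }b\in F.
$$
\end{theorem}

The proof rests on the following structural result.

\begin{prop}\label{structure}
We have $\max_y\nu^{(i)}(y)\ll1/|A|$ for all $i$. Moreover, there are an intertwiner $(\varphi,\psi)$ and an integer $N\gg|A|^c$, with $c=c(L,K)>0$, such that
$$
|A+\varphi\{-N,\dots,N\}^d|\ll|A|.
$$
\end{prop}

A \emph{progression} is a set $P=\{\sum_{j\le r}n_jv_j\mid n_j\in\ZZ,\ |n_j|\le N_j\}$ in a rational vector space, with $r=O(1)$. Sums, products and linear images of progressions are progressions. We write $S\prec P$ if $S$ is covered by $O(1)$ translates of $P$. We use the following standard facts; see \cite[Chapters 2, 3 and 5]{TV}.
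\begin{itemize}
\item[(P1)] If $S,S'\prec P$, then $S\pm S'\prec P$.
\item[(P2)] Every fibre of a linear map $\pi$ on $P$ has at most $|P+P|/|\pi(P)|\ll|P|/|\pi(P)|$ elements. Hence, if $S\subseteq P$ and $|S|\gg|P|$, then $|\pi(S)|\gg|\pi(P)|$.
\item[(P3)] (Ruzsa covering) If $\emptyset\ne B\subseteq P$ and $|S+B|\ll|B|$, then $S\prec P$.
\item[(P4)] (Balog--Szemer\'edi--Gowers and Freiman--Ruzsa) If $A\subset\ZZ^d$ contains $\gg|A|^3$ solutions of $a_1+a_2=a_3+a_4$, then a translate of some progression $P\subset\ZZ^d$ with $|P|\ll|A|$ contains $\gg|A|$ points of $A$.
\end{itemize}

We also use the determinantal description of semi-stability \cite{DM,IQS}. If $\dim L(U)\ge\dim U$ for all $U\le\QQ^d$, then there are $n\ge1$ and $B_1,\dots,B_k\in\ZZ^{n\times n}$ such that
$$
\mathbf B=\sum_iB_i\otimes L_i
$$
is invertible over $\QQ$. Fix such a matrix. Its $d\times d$ blocks $\mathbf B_{ab}$ are integer combinations of the $L_i$. Let $C_{ab}$ be the $d\times d$ blocks of $\mathbf B^{-1}$.

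\begin{proof}[Proof of Proposition \ref{structure}]
\textbf{Step 1: $A$ meets a progression.} Put $Y=L[X]$. We have $H(Y)\le H(X)+\log K$, so Corollary \ref{ent}(2) gives
$$
H(Y)-H(L^{(i)}[X])\le d\log K .
$$
For independent $S,S',T$, submodularity of entropy gives
$$
H(S+S'+T)-H(S+S')\le H(S+T)-H(S).
$$
Let $Y'=\sum_iL_iX_i'$ be an independent copy of $Y$, and add its summands to $Y$ one at a time. At the $i$-th step, take $S=\sum_{l\ne i}L_lX_l$ and $T=L_iX_i'$. Each step raises the entropy by at most $d\log K$.

Let $X'$ be an independent copy of $X$. Applying Corollary \ref{ent}(2) to $X+X'$, we get
$$
H(X+X')\le H(Y+Y')\le\log|A|+(kd+1)\log K .
$$
The collision probability of $X+X'$ is at least $e^{-H(X+X')}$, so (P4) applies. After translating $A$, we have a progression $P$ such that $A_0=A\cap P$ satisfies $|A_0|\gg|A|\gg|P|$.

\smallskip
\textbf{Step 2: all of $A$ is controlled by $P$.} Set $P'=L(P)$. Applying (P2) to $A_0^k\subseteq P^k$ gives
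$$
|P'|\ll|L(A_0)|\ll|A|,\qquad |L^{(i)}(A_0)|\gg|L^{(i)}(P)|.
$$
Corollary \ref{ent}(2), for the uniform measure on $P$, gives $|P|\le|P'|^{1-1/d}|L^{(i)}(P)|^{1/d}$. Hence
\begin{equation}\label{large}
|L^{(i)}(A_0)|\gg|L^{(i)}(P)|\gg|A|.
\end{equation}
Since $L_iA+L^{(i)}(A_0)\subseteq L(A)$ and $L^{(i)}(A_0)\subseteq P'$, (P3) shows that $L_iA\prec P'$.

The progression $\mathbf B(P^n)$ has $|P|^n\gg|A|^n$ elements, and $\mathbf B(P^n)\prec(P')^n$ by (P1). Thus $|(P')^n+\mathbf B(P^n)|\ll|\mathbf B(P^n)|$, and (P3) gives $(P')^n\prec\mathbf B(P^n)$. Applying $\mathbf B^{-1}$ and projecting to a factor, we obtain $C_{ab}P'\prec P$. Consequently,
\begin{equation}\label{cover}
C_{ab}L_iA\prec P\quad\text{and}\quad C_{ab}L_iP\prec P\qquad\text{for all }a,b,i.
\end{equation}
The identity matrix $I=\sum_bC_{1b}\mathbf B_{b1}$ is an integer combination of the matrices $C_{ab}L_i$. Therefore $A\prec P$. Now $A^k\prec P^k$, so (P2) and \eqref{large} give $\nu^{(i)}(y)\ll1/|A|$.

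\smallskip
\textbf{Step 3: the intertwiner.} Let $\mathcal A$ be the $\QQ$-algebra generated by the matrices $C_{ab}L_i$. It contains $I$. If $U\le\QQ^d$ is $\mathcal A$-invariant, then $\mathbf B^{-1}$ maps $L(U)^n$ into $U^n$, so $\dim L(U)\le\dim U$. By \eqref{stable}, $\QQ^d$ is a simple $\mathcal A$-module. It is also faithful, so Wedderburn's theorem shows that $\mathcal A$, as a left module, is a direct sum of copies of $\QQ^d$.

Fix module embeddings $\iota_1,\dots,\iota_s:\QQ^d\to\mathcal A$ whose images span $\mathcal A$. After scaling them, we may assume that each $\iota_l(e_j)$ is an integer matrix, and also an integer combination of products of the $C_{ab}L_i$. These choices depend only on $L$. By \eqref{cover} and (P1), $\iota_l(e_j)P\prec P$.

Since $P$ has bounded rank and $|P|\gg|A|$, it contains $\{-N,\dots,N\}v$ for some $0\ne v\in\ZZ^d$ and $N\gg|A|^c$. As $I\in\mathcal A$, the integer matrix $\varphi$ defined by $\varphi(u)=\iota_l(u)v$ is non-zero for some $l$. It commutes with $\mathcal A$, so it is non-singular by Schur's lemma. Moreover,
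$$
\varphi\{-N,\dots,N\}^d\subseteq\sum_j\iota_l(e_j)P\prec P .
$$
Together with $A\prec P$, this gives $|A+\varphi\{-N,\dots,N\}^d|\ll|A|$.

Finally, put $\psi=\sum_a\mathbf B_{1a}\varphi C_{a1}$. Since $\varphi$ commutes with $C_{a1}L_i$, we have $\psi L_i=L_i\varphi$. It follows that $\psi\ZZ^d=\psi L(\ZZ^d)=L(\varphi\ZZ^d)\subseteq\ZZ^d$. It also follows that $(I_n\otimes\psi)\mathbf B=\mathbf B(I_n\otimes\varphi)$, so $|\det\psi|=|\det\varphi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{period}]
Take $(\varphi,\psi)$ and $N$ from Proposition \ref{structure}, and let $m\ge1$. For $\mathbf x\in A^m$, put
$$
\nu_{i,\mathbf x}=\frac1m\sum_{l=1}^m\nu^{(i)}(\cdot-L_ix_l).
$$
If $\mathbf x$ is uniformly random, this is an average of $m$ independent terms with mean $\nu$. Thus
$$
\EE\|\nu_{i,\mathbf x}-\nu\|_{\ell^2}^2\le\frac{\|\nu^{(i)}\|_{\ell^2}^2}{m}\ll\frac1{m|A|}.
$$
Both $\nu$ and $\nu_{i,\mathbf x}$ are supported on $L(A)$. By the Cauchy--Schwarz and Markov inequalities, there is a set $\mathcal G\subseteq A^m$ with $|\mathcal G|\ge|A|^m/2$ on which $\|\nu_{i,\mathbf x}-\nu\|_{\ell^1}\ll m^{-1/2}$ for all $i$. If both $\mathbf x$ and $\mathbf x+(t,\dots,t)$ lie in $\mathcal G$, then
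\begin{equation}\label{shift}
\|\nu(\cdot-L_it)-\nu\|_{\ell^1}\ll m^{-1/2}\qquad\text{for all }i.
\end{equation}

For $q=0,\dots,N$, consider the set $\prod_{j=1}^d\big(\mathcal G+(q\varphi e_j,\dots,q\varphi e_j)\big)$. Each of these sets has at least $2^{-d}|A|^{md}$ elements, and all lie in a common set of size $(O(|A|))^{md}$. If $|A|$, and hence $N$, is large in terms of $m$, two of them meet. So there is $q\ge1$ such that \eqref{shift} holds for $t=q\varphi e_1,\dots,q\varphi e_d$.

Since $L(\ZZ^d)=\ZZ^d$, each $b\in F$ is a fixed integer combination of the vectors $L_ie_j$. Then $q\psi b$ is the same combination of the vectors $L_i(q\varphi e_j)$. By the triangle inequality, the intertwiner $(q\varphi,q\psi)$ works once $m$ is large in terms of $L,K,F,\delta$.
\end{proof}

\section{Geometric data and couplings}\label{geom-sec}

\subsection{A character formula for the capacity}

\begin{lemma}\label{geometric}
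If $M$ is geometric, then $\capa(M)=1$.
\end{lemma}

\begin{proof}
We have $\sum_i\|M_i\|_1=d$. By polar decomposition, it suffices to prove that $\sum_i\|e^SM_ie^{S'}\|_1\ge d$ for traceless symmetric matrices $S,S'$.

Put $f_i(t)=\|e^{tS}M_ie^{tS'}\|_1$. For a unitary matrix $O$, the entire function $\zeta\mapsto\tr(Oe^{\zeta S}M_ie^{\zeta S'})$ is bounded in modulus by $f_i(\operatorname{Re}\zeta)$. Applying the three lines theorem and maximising over $O$ shows that $f_i$ is log-convex, hence convex.

Write $M_i=O_i|M_i|$ with $O_i$ orthogonal. Then $f_i(t)\ge\tr(O_i^Te^{tS}M_ie^{tS'})$, with equality at $t=0$. Therefore
$$
f_i(1)\ge f_i(0)+f_i'(0+)\ge\|M_i\|_1+\tr(S|M_i^T|)+\tr(S'|M_i|).
$$
Summing over $i$ proves the lemma.
\end{proof}

\subsection{A Kempf--Ness theorem for couplings}
We regard a real tuple $M$ as the $d\times kd$ matrix $[M_1\cdots M_k]$. Let $\mathcal C$ be the compact convex set of positive semi-definite $kd\times kd$ matrices whose diagonal $d\times d$ blocks equal $I$. For $0<\eta<1$, put
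$$
\omega(\eta)=-\tfrac d2\log(1-\eta)-\tfrac{kd}2\eta\log\eta .
$$
This tends to $0$ with $\eta$.

\begin{prop}\label{KN}
We have $\capa(L)>0$. For each $0<\eta<1$, there are $g,g'\in\GL_d(\RR)$ with $\det g\det g'=1$ and a positive definite $\Gamma\in\mathcal C$ such that $M=gLg'$ and $S=M\Gamma M^T$ satisfy
\begin{gather}
M^TS^{-1}M+\eta\Gamma^{-1}=\operatorname{diag}(\Theta_1,\dots,\Theta_k),\qquad\sum_i\Theta_i=(1+k\eta)I,\label{balanced}\\
\tfrac12\log\det S+\tfrac\eta2\log\det\Gamma\ge\log\capa(L)-\omega(\eta).\label{value}
\end{gather}
\end{prop}

\begin{proof}
We first check that $L$ is $\sigma$-polystable over $\RR$. The largest complex maximiser of $\dim U-\dim L(U)$ is invariant under $\operatorname{Aut}(\CC)$, hence rational. So $L$ is semi-stable over $\CC$. The sum of its stable complex subrepresentations is likewise rational. It is non-zero and has weight zero, so it is all of $L$. Thus $L$ is polystable over $\CC$. Averaging an equivariant projection with its complex conjugate shows that every real subrepresentation of weight zero is a direct summand, as required.

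By the Kempf--Ness theorem for real quiver representations \cite[Section 4.1]{CD}, polystability implies that the orbit
$$
\mathcal O=\{gLg'\mid g,g'\in\GL_d(\RR),\ \det g\det g'=1\}
$$
is closed. It does not contain $0$, so $\capa(L)>0$. For a $d\times kd$ matrix $M$ of rank $d$, and in particular for $M\in\mathcal O$, set
$$
G(M)=\max_{\Gamma\in\mathcal C}\Big(\tfrac12\log\det(M\Gamma M^T)+\tfrac\eta2\log\det\Gamma\Big).
$$
The objective is strictly concave on the positive definite $\Gamma$ and equals $-\infty$ at singular $\Gamma$. So the maximiser is unique and positive definite, and it depends continuously on $M$. By the envelope theorem, $G$ is differentiable, and its derivative is computed with $\Gamma$ held fixed. Note that $G(gM)=G(M)+\log|\det g|$.

Take a minimising sequence for $G$ in $\mathcal O$. After left multiplication by elements of $\SL_d(\RR)$, each term satisfies $MM^T=\lambda I$ for some $\lambda>0$. The choice $\Gamma=I$ gives $G(M)\ge\frac d2\log\lambda$, so the sequence is bounded. Since $\mathcal O$ is closed, $G$ attains its minimum at some $M\in\mathcal O$. Let $\Gamma$ be the corresponding maximiser.

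Varying the off-diagonal blocks of $\Gamma$ shows that $\Theta=M^TS^{-1}M+\eta\Gamma^{-1}$ is block diagonal. For any $d\times d$ matrix $E$, the curve $(e^{-t\tr E/d}M_ie^{tE})_i$ lies in $\mathcal O$. Differentiating $G$ along it at $t=0$ gives
$$
\tr E=\tr\big((I_k\otimes E)\Gamma M^TS^{-1}M\big)=\tr\big((I_k\otimes E)(\Gamma\Theta-\eta I)\big)=\sum_i\tr\big(E(\Theta_i-\eta I)\big).
$$
This proves \eqref{balanced}.

For \eqref{value}, let $\Gamma_0$ maximise $\det(M\Gamma'M^T)$ over $\Gamma'\in\mathcal C$. Choose $g_0\in\SL_d(\RR)$ such that $M'=g_0M$ satisfies $M'\Gamma_0M'^T=\lambda I$. The first-order condition at $\Gamma_0$ says that $\tr(M'\Gamma'M'^T)\le d\lambda$ for all $\Gamma'\in\mathcal C$. Pick orthogonal $O_i$ with $M_i'O_i$ positive semi-definite, and take $\Gamma'=(O_iO_j^T)_{i,j}$. Then
$$
d\lambda\ge\tr\Big[\Big(\sum_iM_i'O_i\Big)^2\Big]\ge\frac1d\Big(\sum_i\|M_i'\|_1\Big)^2\ge d\,\capa(L)^{2/d}.
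$$
Hence $\frac12\log\det(M\Gamma_0M^T)\ge\log\capa(L)$. Evaluating the objective at $(1-\eta)\Gamma_0+\eta I$ gives $G(M)\ge\log\capa(L)-\omega(\eta)$, which is \eqref{value}.
\end{proof}

\subsection{Couplings from geometric data}
We use two facts about the F\"ollmer drift on a time interval $[0,T]$; see \cite{Leh}.
\begin{itemize}
\item[(F1)] Let $W$ be a Brownian motion with positive definite covariance $S$, relative to some filtration. If $u$ is progressively measurable and square integrable, then
$$
\KL\Big(\operatorname{law}\big(W_T+\textstyle\int_0^Tu_t\,dt\big)\ \Big\|\ N(0,TS)\Big)\le\frac12\,\EE\int_0^T\langle S^{-1}u_t,u_t\rangle\,dt .
$$
\item[(F2)] Let $S=I$, and let $\mu$ be a probability measure with bounded density and bounded support. There is a drift $u$, which is a non-anticipating function of $W$, such that $W_T+\int_0^Tu_t\,dt$ has law $\mu$ and equality holds in (F1).
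\end{itemize}
In (F2), bounded support makes the coefficient of F\"ollmer's equation Lipschitz on each $[0,T']$ with $T'<T$. The solution is therefore strong, which is why $u$ is a function of $W$.

\begin{theorem}\label{coupling}
Let $0<\eta<1$. Let $z$ be a discrete random variable, and for each of its values let $\Omega_z\subset\RR^d$ be a bounded Borel set of positive volume. Let $\mathbf z=(z_1,\dots,z_k)$ consist of independent copies of $z$. There are random vectors $R_1,\dots,R_k$ such that, given $\mathbf z$, each $R_i$ is uniform on $\Omega_{z_i}$, and
$$
h\Big(\sum_iL_iR_i\ \Big|\ \mathbf z\Big)\ge\EE\log\vol\Omega_z+\log\capa(L)+\eta\Delta-\omega(\eta)-\eta .
$$
Here $\Delta=\sum_ih(R_i\mid\mathbf z)-h(R_1,\dots,R_k\mid\mathbf z)\ge0$.
\end{theorem}

\begin{proof}
The statement is invariant under the change of bases in Proposition \ref{KN}, so we may replace $L$ by $M$. Let $W=(W^1,\dots,W^k)$ be a Brownian motion with covariance $\Gamma$, independent of $\mathbf z$. Each $W^i$ is a standard Brownian motion.

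Let $\mu_z$ be the uniform measure on $\Omega_z$. Let $u^i$ be the drift in (F2) for $\mu_{z_i}$ and $W^i$, and set $R_i=W^i_T+\int_0^Tu^i_t\,dt$. Write $R=(R_1,\dots,R_k)$. Since the $z_i$ have the same law, the matrix
$$
J=\EE\int_0^Tu^i_t(u^i_t)^T\,dt
$$
does not depend on $i$. By (F2), $\frac12\tr J=\EE\KL(\mu_z\|N(0,TI))$.

Condition on $\mathbf z$, and apply (F1) to $MW$ and to $W$. Averaging over $\mathbf z$ and using \eqref{balanced}, we get
\begin{multline*}
\EE\KL\big(\operatorname{law}(MR\mid\mathbf z)\,\|\,N(0,TS)\big)+\eta\,\EE\KL\big(\operatorname{law}(R\mid\mathbf z)\,\|\,N(0,T\Gamma)\big)\\
\le\frac12\sum_i\tr(\Theta_iJ)=(1+k\eta)\,\EE\KL(\mu_z\|N(0,TI)).
\end{multline*}
For a random vector $V$ in $\RR^m$,
$$
\KL\big(\operatorname{law}V\,\|\,N(0,T\Sigma)\big)=-h(V)+\tfrac m2\log(2\pi T)+\tfrac12\log\det\Sigma+\tfrac1{2T}\EE\langle\Sigma^{-1}V,V\rangle .
$$
When we substitute this formula, the terms in $\log(2\pi T)$ cancel. The quadratic terms on the left are non-negative. The one on the right is at most $\eta$ for large $T$, since the sets $\Omega_z$ are bounded. Hence
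$$
h(MR\mid\mathbf z)+\eta h(R\mid\mathbf z)\ge(1+k\eta)\,\EE\log\vol\Omega_z+\tfrac12\log\det S+\tfrac\eta2\log\det\Gamma-\eta .
$$
Now use \eqref{value} and the identity $h(R\mid\mathbf z)=k\,\EE\log\vol\Omega_z-\Delta$.
\end{proof}

\section{Structural results for sums of linear transformations}\label{final-sec}

\subsection{Proof of Theorem \ref{main}}
We take integer parts of vectors coordinatewise. Let $F\subset\ZZ^d$ be a finite set, depending only on $L$, that contains
$$
\Big\lfloor\sum_iL_ir_i\Big\rfloor-\sum_iL_i\lfloor r_i\rfloor\qquad\text{for all }r_1,\dots,r_k\in\RR^d.
$$
Fix $0<\eta<1$ and $0<\delta<1/|F|$. We may assume that $|L(A)|\le\capa(L)|A|$, since otherwise there is nothing to prove. For large $|A|$, Theorem \ref{period} with $K=\capa(L)$ supplies an intertwiner $(\varphi,\psi)$.

\smallskip
\textbf{The coupling.} Let $X$ be uniform on $A$ and let $z=X\bmod\varphi\ZZ^d$. For each value of $z$, let $A_z$ be the part of $A$ in that coset, pick $r_z\in A_z$, and put
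$$
\Omega_z=\varphi^{-1}(A_z-r_z)+[0,1)^d .
$$
Then $\vol\Omega_z=|A_z|$, so $H(z)+\EE\log\vol\Omega_z=\log|A|$. Take $\mathbf z$, $R_i$ and $\Delta$ from Theorem \ref{coupling}, and define
$$
X_i=r_{z_i}+\varphi\lfloor R_i\rfloor,\qquad Y=\sum_iL_iX_i,\qquad Y^*=\sum_iL_ir_{z_i}+\psi\Big\lfloor\sum_iL_iR_i\Big\rfloor .
$$
Each $X_i$ is uniform on $A$. Thus $Y\in L(A)$, and $Y^*-Y\in\psi F$ because $L_i\varphi=\psi L_i$.

The $z_i$ are independent, so $\Delta$ is the relative entropy of the joint law of the pairs $(z_i,R_i)$ with respect to the product of their laws. Under that product, $Y$ has the law $\nu$ of $L[X]$. Data processing gives
\begin{equation}\label{KLbound}
\KL(\operatorname{law}Y\,\|\,\nu)\le\Delta .
\end{equation}

\smallskip
\textbf{A lower bound for $H(Y^*)$.} The class $Y^*\bmod\psi\ZZ^d$ is a function of $\mathbf z$, and it has the same law as $L[X]\bmod\psi\ZZ^d$. Also, $H(\lfloor V\rfloor)\ge h(V)$ for every bounded random vector $V$ with a density. By Corollary \ref{ent}(1) and Theorem \ref{coupling},
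\begin{equation}\label{lower}
\begin{aligned}
H(Y^*)&\ge H(Y^*\bmod\psi\ZZ^d)+H(Y^*\mid\mathbf z)\\
&\ge H(z)+h\Big(\sum_iL_iR_i\ \Big|\ \mathbf z\Big)\\
&\ge\log|A|+\log\capa(L)+\eta\Delta-\omega(\eta)-\eta .
\end{aligned}
\end{equation}
On the other hand, $Y^*$ takes at most $|F|\,|L(A)|\le|F|\,\capa(L)|A|$ values. Therefore
$$
\Delta\le\Delta_0:=\eta^{-1}\big(\log|F|+\omega(\eta)+\eta\big).
$$
Note that $\Delta_0$ does not depend on $A$ or on $\delta$.

\smallskip
\textbf{An upper bound for $H(Y^*)$.} Let $E=\{y\in L(A)\mid y+\psi F\not\subseteq L(A)\}$. For each $y\in E$ there is $b\in F$ with $\nu(y+\psi b)=0$. By the choice of $\psi$, this implies $\nu(E)\le|F|\delta$. Put $p=\mathbb P(Y\in E)$. Applying data processing in \eqref{KLbound} to the indicator of $E$ gives
$$
p\log\frac1{|F|\delta}\le\Delta_0+\log2 .
$$
If $Y\notin E$, then $Y^*\in L(A)$. In any case, $Y^*\in L(A)+\psi F$. Writing $H_2$ for the binary entropy function, we obtain
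\begin{equation}\label{upper}
H(Y^*)\le\log|L(A)|+H_2(p)+p\log|F| .
\end{equation}

Now choose $\delta$ so small, in terms of $L$ and $\eta$, that the bound on $p$ forces $H_2(p)+p\log|F|\le\eta$. For all sufficiently large $|A|$, \eqref{lower} and \eqref{upper} give
$$
\log|L(A)|\ge\log|A|+\log\capa(L)-\omega(\eta)-2\eta .
$$
Since $\eta$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{second}}
For $g,g'\in\SL_d(\RR)$, the inequality of arithmetic and geometric means gives $\|gL_ig'\|_1\ge d|\det L_i|^{1/d}$. Together with Theorem \ref{main}, this proves (1). Part (2) follows from Lemma \ref{geometric} and the identity $\capa(gLg')=|\det g\det g'|\,\capa(L)$.

For (3), take $A=\ZZ^d\cap tg'\Omega$. Then $L(A)\subseteq\ZZ^d\cap tg^{-1}\Omega$. Counting lattice points as $t\to\infty$ gives $\gamma(L)\le|\det g\det g'|^{-1}=\capa(L)$.\qed

\subsection{Exact growth constants}

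\begin{corollary}\label{examples}
\begin{enumerate}
\item Let $L$ be irreducible and coprime, with $L_1$ invertible. Suppose that the matrices $T_i=L_1^{-1}L_i$ commute. They generate a number field of degree $d$, and
$$
\gamma(L)=|\det L_1|\prod_\tau\sum_{i=1}^k|\tau(T_i)|,
$$
where $\tau$ runs over the $d$ complex embeddings of this field.
\item Let $L$ consist of left multiplication by $1$, $\mathbf i$ and $1+\mathbf j$ on the quaternions with integer coordinates. Then $\gamma(L)=(2+\sqrt2)^4$.
\item Let $L_ix=e_i\times x$ on $\ZZ^3$, for $i=1,2,3$. Then $\gamma(L)=8$.
\end{enumerate}
\end{corollary}

Part (1) is the formula of Conlon and Lim \cite{CLb}. To our recollection, the triple in (3) is proposed at the end of that paper as a test case beyond its methods.

\begin{proof}
(1) The commutative algebra generated by the $T_i$ acts irreducibly on $\QQ^d$, so it is a field of degree $d$. Over $\RR$, the $T_i$ are simultaneously block diagonal, acting by $\tau(T_i)$ on copies of $\RR$ and $\CC$. Dividing each block by $\sum_i|\tau(T_i)|$ gives a geometric tuple. Apply Theorem \ref{second} with $\Omega$ a product of intervals and discs.

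(2) The tuple is coprime because $L_1=I$. It is irreducible because a subspace invariant under $\mathbf i$ and $\mathbf j$ is a left ideal in a division algebra. The tuple $L/(2+\sqrt2)$ is geometric, and we take $\Omega$ to be the unit ball.

(3) For $x\ne0$ we have $L(\QQ x)=x^\perp$, which implies irreducibility. Let $B,C$ be the $2\times2$ matrix units $E_{12},E_{21}$. The matrix
$$
\begin{pmatrix}0&I&B\\-I&0&C\\-B&-C&0\end{pmatrix}
$$
has the form $\sum_iL_i\otimes B_i$ with integer $B_i$, and its determinant is $\det(CB-BC)=-1$. So if $gLg'$ is integral, then $(\det g\det g')^2$ is a non-zero integer. Thus $L$ is coprime. Finally, $|L_i|=|L_i^T|=I-e_ie_i^T$, so $L/2$ is geometric. We take $\Omega=[-1,1]^3$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item Coprimality is only a normalisation. Let $L\ne0$ be irreducible, and consider the pairs $g,g'\in\GL_d(\QQ)$ for which $gLg'$ is integral. For these pairs, $|\det g\det g'|^n|\det\mathbf B|$ is a positive integer. Hence $|\det g\det g'|$ attains a minimum $m(L)$, and a minimising tuple is coprime. Since $\gamma$ is invariant under rational changes of bases, Theorem \ref{main} gives $\gamma(L)\ge m(L)\capa(L)$.
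\item We do not claim that $\gamma(L)=\capa(L)$ for every irreducible and coprime tuple. Nor does our argument give the power-saving error terms obtained in the cases treated in \cite{CLa,LJM}.
\end{enumerate}
\end{remark}

\end{document}
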